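\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cyc}{\operatorname{Cyc}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\Next}{\operatorname{Next}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
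\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[A projection theorem for arbitrary compact sets]{A quantitative Besicovitch--Federer projection theorem for arbitrary compact sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for compact sets in $\R^d$ with large $n$-dimensional projections, assuming neither Ahlfors--David regularity nor finite Hausdorff measure. Every such set carries a measure of $n$-dimensional growth, with mass at least a constant times the Favard length, whose Jones square function is integrable once it is weighted by a fixed power of the density. The same statement for the first power of the density would be the open half of Vitushkin's conjecture. For sets porous on $n$-planes, we obtain a converse to Marstrand's energy criterion, up to the exponent.
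\end{abstract}

\maketitle

\section{Introduction and statement of results}

What do large projections say about the geometry of a set on which nothing else is assumed? This paper gives an answer in all dimensions and codimensions. We first set up the notation and state the results, then compare them with earlier work, and finally describe the proof. The integers $0<n<d$ are fixed, and $k:=d-n$.

\begin{definition}[Favard length]
For a compact set $E\subset\R^d$, let
\[ \Fav(E):=\int_{G(d,n)}\calH^n(\pi_V(E))\,d\gamma_{d,n}(V), \]
where $\pi_V$ is the orthogonal projection onto $V$, and $\gamma_{d,n}$ is the invariant probability measure on the Grassmannian.
\end{definition}

\begin{definition}[Jones--Wolff capacities]
For a finite Borel measure $\mu$, write
\[ \Theta_\mu(x,r):=\frac{\mu(B(x,r))}{r^n},\qquad
\beta_\mu(x,r)^2:=\inf_L\frac1{r^n}\int_{B(x,r)}\frac{\dist(y,L)^2}{r^2}\,d\mu(y). \]
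Here and below $L$ runs over affine $n$-planes. For $p\ge0$, let $\Gamma_p(E)$ be the supremum of $\mu(E)$ over the measures $\mu$ on $E$ such that $\Theta_\mu\le1$ everywhere, and
\begin{equation}\label{energy}
\int\!\!\int_0^\infty\beta_\mu(x,r)^2\,\Theta_\mu(x,r)^p\,\frac{dr}r\,d\mu(x)\le\mu(E).
\end{equation}
\end{definition}

Condition \eqref{energy} says that $\mu$ is close to a plane at most of those scales where its density is not small. The capacities $\Gamma_p$ are non-decreasing in $p$.

\begin{remark}
The notation $A\lesssim B$ stands for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. The constants $c,C$ depend only on $d$, unless a subscript of $\lesssim$ indicates otherwise.
\end{remark}

Here is the main result.

\begin{thm}\label{mainThm}
There exists $p=p(d)<\infty$ such that
\[ \Fav(E)\lesssim\Gamma_p(E) \]
for every compact set $E\subset\R^d$.
\end{thm}

We record two consequences. Call $E$ \emph{$\lambda$-porous on $n$-planes} if for every $n$-plane $L$, every $x\in L$ and every $r>0$, there is $y\in L\cap B(x,r)$ with $B(y,\lambda r)\cap E=\emptyset$. All uniformly disconnected sets have this property, whatever their dimension. Define $W_p(E)$ like $\Gamma_p(E)$, but with the factor $\beta_\mu(x,r)^2$ deleted from \eqref{energy}. For $p=1$ the resulting integral is a multiple of the Riesz $n$-energy, so the energy method of Marstrand, Kaufman and Mattila gives $W_1(E)\lesssim\Fav(E)$, see \cite[Chapter 9]{Mat}. For porous sets this can be reversed, at the cost of the exponent.

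\begin{cor}\label{corPorous}
Let $E\subset\R^d$ be compact and $\lambda$-porous on $n$-planes. Then
\[ \Fav(E)\lesssim_\lambda W_{p'}(E) \]
for some $p'=p'(d,\lambda)<\infty$. In particular, if $E$ meets $N_j$ dyadic cubes of side-length $2^{-j}$, then
\[ \Fav(E)\lesssim_\lambda\Big(\sum_{j\in\Z}(2^{-jn}N_j)^{-p'}\Big)^{-1/p'}. \]
\end{cor}

Thus almost all projections of such a set are null as soon as $N_j=O(2^{jn}j^{1/p'})$ for $j\to\infty$. This condition allows the measure $\calH^n|_E$ to be non-$\sigma$-finite. The second consequence is that a lower density bound removes the weight.

\begin{cor}\label{corLower}
Let $0<\tau\le1\le A$, and let $E\subset\R^d$ be a compact set with $\calH^n(E\cap B(x,r))\ge r^n/A$ for all $x\in E$ and $0<r\le\diam(E)$. If $\Fav(E)\ge\tau\calH^n(E)$, then
\[ \Gamma_1(E)\ge\Gamma_0(E)\gtrsim(\tau/A)^p\Fav(E). \]
\end{cor}

Let us place these results in context. By the Besicovitch--Federer theorem \cite[Chapter 18]{Mat}, a set of finite $\calH^n$-measure and positive Favard length has a rectifiable part of positive measure. David and Semmes \cite{DS} asked for a quantitative version for Ahlfors--David regular (ADR) sets. Tao \cite{Tao} quantified Besicovitch's argument under multiscale hypotheses. Martikainen and Orponen \cite{MO} found big pieces of Lipschitz graphs in ADR sets whose projections satisfy an $L^2$-bound on a ball of directions. Orponen \cite{O} did the same assuming plenty of big projections at all scales, and D\k{a}browski \cite{D} treated planar ADR sets with large Favard length. Without regularity a big piece of a Lipschitz graph need not exist, even for sets of finite length \cite{CDOV}. This is why the conclusion of Theorem \ref{mainThm} is phrased with $\beta$-numbers.

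The main motivation for dropping regularity is Vitushkin's conjecture. In the plane, $\Gamma_1$ is comparable to analytic capacity \cite{To,AT}, and for $n=d-1$ it is comparable to Lipschitz harmonic capacity \cite{DT}. The open half of the conjecture, in its quantitative form, is therefore the planar inequality $\Fav(E)\lesssim\Gamma_1(E)$; see \cite{CDD} for its current status. The reverse inequality is false \cite{JM}. For non-regular sets, lower bounds for $\Gamma_1$ are known under stronger hypotheses on the projections. Chang and Tolsa \cite{CT} assume the $L^2$-bound of \cite{MO}, while \cite{DV,D} assume big projections at all locations and scales. Theorem \ref{mainThm} uses the single number $\Fav(E)$, and is linear in it.

We stress that we do not prove Vitushkin's conjecture. Our exponent $p$ is large, and the method does not give $p=1$.

\subsection{Outline of the proof}

Write $x=(x',x'')\in\R^n\times\R^k$. From now on $|x|$ is the maximum norm of a vector, and $|I|$ is the Lebesgue measure of a set. For an $n\times k$ matrix $t$, put
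\[ P_t(x):=x'-tx'',\qquad I_0:=[-\tfrac12,\tfrac12)^{n\times k}. \]
Theorem \ref{mainThm} is a consequence of the following statement, in which the measures $\mu_t$ may well be mutually singular.

\begin{thm}\label{familyThm}
Let $(\mu_t)_{t\in I_0}$ be a measurable family of measures on a compact subset of $\R^d$, such that $P_{t\sharp}\mu_t$ is dominated by Lebesgue measure for every $t$. Then $\mu:=\int_{I_0}\mu_t\,dt$ satisfies $\Theta_\mu\lesssim1$, and
\[ \iint_{\{\Theta_\mu(x,r)\ge\theta\}}\beta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\lesssim\theta^{-C}\|\mu\|,\qquad0<\theta\le1. \]
\end{thm}

\begin{proof}[Proof of Theorem \ref{mainThm}]
The map $t\mapsto(\ker P_t)^\perp$ is a chart of $G(d,n)$, and finitely many rotations of the image of $I_0$ cover $G(d,n)$. After rotating $E$, we thus have $\int_{I_0}|P_t(E)|\,dt\gtrsim\Fav(E)$. Send $u\in P_t(E)$ to the lexicographically smallest point of $E\cap P_t^{-1}\{u\}$. This map is Borel in $(t,u)$. Let $\mu_t$ be the image of Lebesgue measure on $P_t(E)$ under it. Then $\mu(E)\gtrsim\Fav(E)$. Apply Theorem \ref{familyThm}, sum over dyadic values of $\theta$ with $p=C+1$, and multiply $\mu$ by a small constant.
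\end{proof}

Theorem \ref{familyThm} rests on a main lemma and a main proposition. Both concern a single non-zero finite Borel measure $\sigma$ on $\R^d$, and we write $\langle F\rangle:=\|\sigma\|^{-1}\int F\,d\sigma$.

Let $I$ be a half-open dyadic subcube of $I_0$, with centre $t_I$ and side-length $\alpha_I$. It defines the norm
\[ \|x\|_I:=\sup_{t\in I}|P_t(x)|=|P_{t_I}(x)|+\frac{\alpha_I}2\sum_{j=1}^k|x''_j|, \]
with closed balls $B_I(x,r)$ and distance $\dist_I$. The balls are tubes of width $\sim r$ and length $\sim r/\alpha_I$. We have
\begin{equation}\label{norms}
\frac{\alpha_J}{2\alpha_I}\|x\|_I\le\|x\|_J\le\|x\|_I,\qquad J\subset I.
\end{equation}
A \emph{radius} will mean a number in $2^\Z$, and an \emph{interval} of radii is a finite set of consecutive radii.

\begin{definition}[Peaks and cycles]
Let $D>0$. A radius $r$ is a \emph{$D$-peak} of $(x,I)$ if $x$ lies in some ball $B_I(z,r)$ with $\sigma(B_I(z,r))\ge Dr^n$. Put
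\[ b_I^D(x,r):=\inf_L\Big[\frac1{r^n}\int_{B_I(x,r)}\frac{\dist_I(y,L)^2}{r^2}\,d\sigma(y)+D\,\frac{\dist_I(x,L)^2}{r^2}\Big]. \]
A \emph{$D$-cycle} of $(x,I)$ is an interval $S$ of radii which contains a $D$-peak and satisfies $\sum_{r\in S}b_I^D(x,r)\ge D$. The maximal number of disjoint $D$-cycles is denoted by $\Cyc_I^D(x)\in[0,\infty]$.
\end{definition}

\begin{remark}\label{basic}
The following facts will be used repeatedly.
\begin{itemize}
\item[(a)] $b_I^D$ is non-decreasing in $D$.
\item[(b)] If $J\subset I$, then every $D$-peak of $(x,I)$ is a $D$-peak of $(x,J)$, and $b_J^D\ge(\alpha_J/2\alpha_I)^2b_I^D$. This follows from \eqref{norms}.
\item[(c)] Suppose that each of $m$ intervals contains a $D$-peak and satisfies $\sum b_I^D(x,r)\ge\lambda D$, where $0<\lambda\le1$. If no radius lies in more than $M$ of them, then $m\le2M\lambda^{-1}(\Cyc_I^D(x)+1)$. Indeed, one can select at least $m/M$ disjoint intervals, and merge them in consecutive groups of $\lceil1/\lambda\rceil$.
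\end{itemize}
\end{remark}

\begin{definition}[Conical densities]
For $z''\ne0$ and $\ell\in2^\Z$, let
\[ k_I(z):=\frac{\calH^{nk-n}(\{t\in I:P_t(z)=0\})}{|I|\,|z''|^n},\qquad
f_I(x,\ell):=\int_{A(x,\ell)}k_I(y-x)\,d\sigma(y), \]
where $A(x,\ell):=\{y:\ell\le|y''-x''|<2\ell\}$. Also put $\rho_I(\ell):=C_0\alpha_I\ell$, where $C_0\ge2k$ is a fixed power of $2$.
\end{definition}

If $I$ is divided into congruent subcubes $J$, then $f_I(x,\ell)$ is the average of the numbers $f_J(x,\ell)$. In other words, $I\mapsto f_I(x,\ell)$ is a martingale. Moreover,
\begin{equation}\label{kernel}
k_I(z)\lesssim(\alpha_I|z''|)^{-n},\quad\text{and}\quad k_I(z)\sim(\alpha_I|z''|)^{-n}\ \text{ if }|P_{t_I}(z)|\le\tfrac14\alpha_I|z''|,
\end{equation}
because in the latter case the affine space $\{t:P_t(z)=0\}$ passes within $\alpha_I/4$ of $t_I$. Finally, $k_I(z)\ne0$ implies $\|z\|_I\le k\alpha_I|z''|$, so
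\begin{equation}\label{coneToBall}
\sigma\big(B_I(x,\rho_I(\ell))\cap A(x,\ell)\big)\gtrsim f_I(x,\ell)\,\rho_I(\ell)^n.
\end{equation}
The linear map $x\mapsto(P_{t_I}(x),\alpha_Ix'')$ carries all these notions for $I$ to the same notions for $I_0$ and the image of $\sigma$, with $\ell$ replaced by $\alpha_I\ell$.

The main lemma says that cycles produce mass in cones.

\begin{lemma}\label{mainLemma}
There exists $\delta_1=\delta_1(d)>0$ with the following property. Let $\Con_I^D(x)$ be the maximal number of disjoint $D$-cycles of $(x,I)$, each containing a radius $\rho_I(\ell)$ with $f_I(x,\ell)\ge\delta_1D$. Then, for all $I$, $D$ and integers $N\ge1$,
\[ \langle\min(\Cyc_I^D,N)\rangle\lesssim\langle\min(\Con_I^D,N)\rangle+\langle\min(\Cyc_I^{2D},N)\rangle+1. \]
\end{lemma}

The main proposition bounds the number of cycles in terms of
\[ M_t(x):=\sup_{r>0}r^{-n}\sigma(\{y:|P_t(y-x)|\le2r\}). \]

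\begin{proposition}\label{mainProp}
Let $H\ge2$, and let $N\ge1$ be an integer. Assume that $G\subset I_0$ is measurable, $|G|\ge1/H$, and
\begin{equation}\label{hyp}
\sigma(\{x:M_t(x)>H\})\le\|\sigma\|/N,\qquad t\in G.
\end{equation}
Then $\langle\min(\Cyc_{I_0}^{1/H},N)\rangle\le H^{C_*}$, where $C_*\ge1$ depends only on $d$.
\end{proposition}

To prove the proposition, we choose $I$ and $D$ so as to nearly maximise the number of $D$-cycles, multiplied by large powers of $D$ and of the density of $G$ in $I$. The main lemma supplies many martingales $f_I(x,\ell)$, and we run them until the density of $G$ changes. The survivors give new cycles, either at a much higher density $D$, or in a cube where $G$ is denser. Both outcomes are incompatible with maximality. In the second case it is essential that $D$ does not decrease, not even by a constant factor. Remark \ref{basic}(b) makes this possible, and it is the reason why the final bound is polynomial. In Section \ref{secFamily}, a convexity argument reduces Theorem \ref{familyThm} to the proposition.

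Several ingredients have earlier sources. Studying the directions in which a point sees the rest of the set goes back to Besicovitch. Counting the scales at which a cone carries mass comes from \cite{MO}, and the main lemma is a local counting variant of the corona construction in \cite{CT}. Increasing the density of good directions, while working with tubes adapted to them, is the strategy of \cite{D}. Pigeonholing a range of scales on which a monotone quantity is nearly constant is used in \cite{Tao}.

\section{Proof of the main lemma}\label{secLemma}

We may assume that $I=I_0$, and we drop it from the notation. Then $|x|/2\le\|x\|\le d|x|$. Fix a power of two $C_1\ge2d$, so that $3Q\subset B(x,C_1\ell(Q))$ whenever $Q$ is a cube of side-length $\ell(Q)$ and $x\in Q$. The centre of $Q$ is $c_Q$.

By the one-third trick, there are $2^d$ dyadic grids in $\R^d$ such that every ball $B(z,r)$, $r\in2^\Z$, lies in a cube of side-length $16r$ from one of them. Fix one such grid $\calD$. Call $R\in\calD$ a \emph{peak cube} if it contains a ball $B_R$ of radius $\ell(R)/16$ with
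\[ \sigma(B_R)\ge D(\ell(R)/16)^n. \]
Let $\Cyc_\calD(x)$ be the maximal number of disjoint $D$-cycles, each containing a radius $\ell(R)/16$ with $R\ni x$ a peak cube. Since $\Cyc^D\le\sum_\calD\Cyc_\calD$, it suffices to estimate $\Cyc_\calD$.

\subsection{Trials}
For $Q\in\calD$ and $z\in\R^d$, put
\[ b(z,Q):=\inf_L\Big[\frac1{\ell(Q)^n}\int_{3Q}\frac{\dist(y,L)^2}{\ell(Q)^2}\,d\sigma(y)+D\,\frac{\dist(z,L)^2}{\ell(Q)^2}\Big]. \]
Then
\begin{equation}\label{compare}
b^D(x,\ell(Q)/16)\lesssim b(x,Q)\lesssim b^D(x,C_1\ell(Q)),\qquad x\in Q.
\end{equation}
Also $b(x,Q)\le2b(z,Q)+2D\|x-z\|^2/\ell(Q)^2$. Hence, for cubes $Q^*\subset R$,
\begin{equation}\label{move}
\sum_{Q^*\subset Q\subset R}b(x,Q)\le2\sum_{Q^*\subset Q\subset R}b(z,Q)+CD,\qquad x,z\in Q^*.
\end{equation}

Let $K$ be a large constant, and let $R\ni x$ be a peak cube. The \emph{trial} of $x$ starting at $R$ consists of the cubes $Q$ with $x\in Q\subset R$, down to and including the first cube $Q^*$ for which
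\[ \sum_{Q^*\subset Q\subset R}b(c_{Q^*},Q)\ge KD. \]
If there is no such cube, the trial is infinite. The first trial of $x$ starts at the largest peak cube containing $x$, if there is any; peak cubes have bounded size because $\sigma$ is finite. Each later trial starts at the largest peak cube which contains $x$ and lies strictly inside the last cube of the previous trial.

If $R$ starts the $j$th trial of one of its points, then it starts the $j$th trial of all of them. Let $\calR$ be the family of cubes which start one of the first $N$ trials.

By \eqref{move}, the sum of $b(x,Q)$ over a trial, with its last cube removed, is $\lesssim KD$. By \eqref{compare}, the radii $\ell(Q)/16$ of one trial can therefore meet only $\lesssim K$ disjoint $D$-cycles. Every peak cube containing $x$ belongs to a trial of $x$, so
\begin{equation}\label{cycByTrials}
\int\min(\Cyc_\calD,N)\,d\sigma\lesssim K\sum_{R\in\calR}\sigma(R).
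\end{equation}
In the other direction, if $K$ is large, \eqref{move} shows that every finite trial of $x$ satisfies
\begin{equation}\label{trialSum}
\sum_{Q^*\subset Q\subset R}b(x,Q)\ge KD/4.
\end{equation}
The \emph{span} of a finite trial is the interval of radii between $\ell(Q^*)/64$ and $64C_0C_1\ell(R)$. The spans of the trials of $x$ have bounded overlap. For large $K$, each of them has $\sum b^D(x,r)\ge2D$, by \eqref{compare} and \eqref{trialSum}.

\subsection{Successful trials}
Let $\delta>0$ be small. A cube $Q\in\calD$ of side-length $\ell$ is
\begin{itemize}
\item \emph{dense}, if $\sigma(3Q)\ge2D(C_1\ell)^n$;
\item \emph{heavy}, if $\sigma(3Q)\ge\delta D\ell^n$;
\item \emph{shaded}, if there is a heavy cube $P\in\calD$ of side-length $\ell$ with $|c_P'-c_Q'|\le\ell$ and $16\ell\le|c_P''-c_Q''|\le64\ell$.
\end{itemize}
If $Q\ni x$ is dense, then $C_1\ell$ is a $2D$-peak of $x$. If $Q\ni x$ is shaded and $y\in3P$, then $|y'-x'|\le3\ell$ and $14\ell\le|y''-x''|\le66\ell$. In this case \eqref{kernel} gives $f(x,\tilde\ell)\ge c\delta D=:\delta_1D$ for some dyadic $\tilde\ell\in[8\ell,64\ell]$.

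Write $Q(x,\ell)$ for the cube of side-length $\ell$ containing $x$. The definitions show that
\begin{equation}\label{shade}
\begin{gathered}
\text{if }|x'-y'|\le\ell,\quad17\ell\le|x''-y''|<34\ell,\quad\text{and }Q(y,\ell)\text{ is heavy,}\\
\text{then }Q(x,\ell)\text{ is shaded.}
\end{gathered}
\end{equation}

For $R\in\calR$, let $F_R$ consist of the points $x\in R$ whose trial starting at $R$ is finite and has no dense cube, and for which none of the cubes $Q(x,\ell)$ with $\ell(Q^*)/64\le\ell\le\ell(R)$ is shaded. We will prove that
\begin{equation}\label{failure}
\sigma(F_R)\lesssim(\delta+K^{-1})D\ell(R)^n.
\end{equation}

Assume this for the moment, and fix $\delta$ and $K$ so that $\sigma(F_R)\le\sigma(B_R)/2$. If $R$ is not dense, then $\sigma(R)\lesssim\sigma(B_R\setminus F_R)$. Hence, whether $R$ is dense or not, a proportion $\gtrsim1$ of the points $x\in R$ satisfy one of the following:
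\begin{enumerate}
\item the trial is infinite;
\item the trial is finite and has a dense cube, so its span is a $2D$-cycle;
\item the trial is finite, $x\in B_R$, and one of the cubes $Q(x,\ell)$ above is shaded, so the span is a cycle of the kind counted by $\Con^D(x)$.
\end{enumerate}
For a fixed $x$, the number of cubes $R\in\calR$ for which one of these occurs is $\lesssim1+\min(\Cyc^{2D}(x),N)+\min(\Con^D(x),N)$. Together with \eqref{cycByTrials}, this proves Lemma \ref{mainLemma}.

\subsection{Proof of \eqref{failure}}
Let $F^1$ be the set of those $x\in F_R$ whose trial has a cube that is not heavy, and let $\ell_x$ be the side-length of the largest such cube. Fix $x\in F^1$. We claim that
\begin{equation}\label{column}
\sigma(\{y\in F^1:\ell_y\le\ell_x,\ |y'-x'|\le\ell_x/64\})\lesssim\delta D\ell_x^n.
\end{equation}
Let $y$ belong to this set. If $|y''-x''|<\ell_x$, then $y\in3Q(x,\ell_x)$, a set of measure at most $\delta D\ell_x^n$. Otherwise, choose $\ell\in2^\Z$ with $17\ell\le|y''-x''|<34\ell$. Then $\ell_x/64\le\ell\le\ell(R)$, so $Q(x,\ell)$ is not shaded. By \eqref{shade}, the cube $Q(y,\ell)$ is not heavy, which forces $\ell\le\ell_y\le\ell_x$. There are only $\lesssim1$ possible cubes $Q(y,\ell)$, and \eqref{column} follows.

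Select points $x_i\in F^1$ greedily, in decreasing order of $\ell_x$, so that the cubes $\{u\in\R^n:|u-x_i'|\le\ell_{x_i}/128\}$ are disjoint. Then $\sum_i\ell_{x_i}^n\lesssim\ell(R)^n$, and the sets in \eqref{column} with $x=x_i$ cover $F^1$. Thus $\sigma(F^1)\lesssim\delta D\ell(R)^n$.

It remains to treat $F^2:=F_R\setminus F^1$, which we may assume non-empty. Let $\calT$ be the family of all cubes in the trials of the points of $F^2$ starting at $R$. These cubes are heavy, and neither dense nor shaded. The family $\calT$ contains all ancestors of its cubes up to $R$. Applying \eqref{shade} to suitable ancestors, we find that
\[ |c_P''-c_Q''|\le34\max\{|c_P'-c_Q'|,\ell(P),\ell(Q)\},\qquad P,Q\in\calT. \]
In particular, only $\lesssim1$ cubes $P\in\calT$ can have the same projection $P'\subset\R^n$. Define $\varphi\colon\R^n\to\R^k$ by
\[ \varphi_j(u):=\inf_{Q\in\calT}\big[(c_Q'')_j+34|u-c_Q'|+34\ell(Q)\big],\qquad1\le j\le k. \]
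This map is $34$-Lipschitz, and $|y''-\varphi(y')|\lesssim\ell(P)$ whenever $y\in3P$ and $P\in\calT$.

Let $a_P$ be the best affine approximation of $\varphi$ in $L^2(5P')$, and put $\omega(P)^2:=\ell(P)^{-n-2}\int_{5P'}|\varphi-a_P|^2$. Dorronsoro's theorem \cite{Do} says that the sum of $\omega^2\ell^n$ over all dyadic subcubes of $R'$ is $\lesssim\operatorname{Lip}(\varphi)^2\ell(R)^n$. So
\begin{equation}\label{dorronsoro}
\sum_{P\in\calT}\omega(P)^2\ell(P)^n\lesssim\ell(R)^n.
\end{equation}

For $y\in3R$, let $\calT(y):=\{P\in\calT:y\in3P\}$, and let $s(y)\ge0$ be the infimum of the side-lengths in $\calT(y)$. This family has between $1$ and $3^d$ cubes of each dyadic size from $s(y)$ to $\ell(R)$. If $P,\tilde P\in\calT(y)$ and $\ell(\tilde P)=2\ell(P)$, then both $5P'$ and $5\tilde P'$ contain a cube of side-length $\ell(P)$ centred at $y'$. Therefore
\[ |a_P(y')-a_{\tilde P}(y')|\lesssim\ell(P)(\omega(P)+\omega(\tilde P)). \]
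Also $|y''-a_P(y')|\lesssim\ell(P)$. Denoting the graph of $a_Q$ by $L_Q$ and telescoping, we get
\[ \dist(y,L_Q)\lesssim s(y)+\sum_{P\in\calT(y),\ \ell(P)\le\ell(Q)}\ell(P)\omega(P),\qquad Q\in\calT(y). \]
By the Cauchy--Schwarz inequality,
\[ \sum_{Q\in\calT(y)}\frac{\dist(y,L_Q)^2}{\ell(Q)^2}\lesssim1+\sum_{P\in\calT(y)}\omega(P)^2. \]
We integrate this over $3R$, and use \eqref{dorronsoro} and the bound $\sigma(3P)\lesssim D\ell(P)^n$ for $P\in\calT$. The result is
\[ \sum_{Q\in\calT}\int_Qb(x,Q)\,d\sigma(x)\lesssim D\sum_{Q\in\calT}\int_{3Q}\frac{\dist(y,L_Q)^2}{\ell(Q)^2}\,d\sigma(y)\lesssim D^2\ell(R)^n. \]
Now \eqref{trialSum} gives $\sigma(F^2)\lesssim K^{-1}D\ell(R)^n$. This proves \eqref{failure}, and with it the main lemma. \qed

\section{Proof of the main proposition}

We need to know that the martingale $f_I(x,\ell)$ concentrates on few subcubes whenever $\sigma$ is flat. The following lemma is proved in Appendix \ref{app}.

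\begin{lemma}\label{flatLemma}
There is a power of two $K_0=K_0(d)\ge2$ such that for every $\delta>0$ there exists $\zeta=\zeta(d,\delta)>0$ with the following property. If $f_I(x,\ell)\ge\delta D$ and $b_I^D(x,\rho_I(\ell))\le\zeta D$, then the average of $f_J(x,\ell)^{1/2}$ over the dyadic subcubes $J\subset I$ of side-length $\alpha_I/K_0$ is at most $\frac12f_I(x,\ell)^{1/2}$.
\end{lemma}

Fix $\zeta:=\zeta(d,\delta_1/4)$. Let $\calI$ be the family of $K_0$-adic subcubes of $I_0$. In this section, all cubes, children and generations refer to $\calI$. Put
\[ w(I):=\frac{|G\cap I|}{|I|},\qquad\calN(I,D):=\langle\min(\Cyc_I^D,N)\rangle. \]
Note that
\begin{equation}\label{peakToMax}
\text{if $(x,I)$ has a $D$-peak, then $M_t(x)\ge D$ for all $t\in I$.}
\end{equation}
By \eqref{hyp}, it follows that $\calN(I,D)\le1$ whenever $w(I)>0$ and $D>H$.

We will choose a small constant $\epsilon$, then a large constant $a$, and then a large constant $q\ge3$, all depending only on $d$. The implicit constants below do not depend on these three.

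\subsection{An extremal pair}
Consider $w(I)^aD^q\calN(I,D)$ for $I\in\calI$ and $D\in[1/H,H]$. Its supremum is finite, and we may assume that it is positive. Choose a pair $(I_*,D)$ attaining at least half of the supremum. Write $w_*:=w(I_*)$ and $\calN_*:=\calN(I_*,D)$. Then
\begin{equation}\label{apriori}
\calN(I,\lambda D)\le2\Big(\frac{w_*}{w(I)}\Big)^a\lambda^{-q}\calN_*+1,\qquad\lambda\ge1,\ w(I)>0.
\end{equation}
Since $\calN(I_0,1/H)\le2H^{a+2q}\calN_*$, it suffices to prove that $\calN_*\lesssim H^C$.

Let $m(x):=\min(\Con_{I_*}^D(x),N)$. If $q$ is large, Lemma \ref{mainLemma} and \eqref{apriori} with $\lambda=2$ give
\begin{equation}\label{manyCones}
\langle m\rangle\le\calN_*\lesssim\langle m\rangle+1.
\end{equation}
For each $x$, choose disjoint $D$-cycles $S_1,\dots,S_{m(x)}$ of $(x,I_*)$, listed from large radii to small, together with $D$-peaks $R_e\in S_e$ and numbers $\ell_e\in2^\Z$ such that
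\[ \rho_{I_*}(\ell_e)\in S_e\quad\text{and}\quad f_{I_*}(x,\ell_e)\ge\delta_1D. \]
There are only countably many possible choices, so this can be done measurably in $x$. The numbers $\ell_e$ are distinct. For $I\subset I_*$, define
\[ g_e(I):=f_I(x,\ell_e)/f_{I_*}(x,\ell_e). \]
This is a non-negative martingale starting from $1$, and $f_I(x,\ell_e)\ge\delta_1Dg_e(I)$.

As $I$ shrinks, the radius $\rho_I(\ell_e)$ decreases. The next observation says that it raises the density at every radius which it passes.

\begin{lemma}\label{gather}
Fix $x$, a cube $I\subset I_*$, a radius $r$, and a set $\calE$ of indices. Assume that every $e\in\calE$ satisfies $\rho_I(\ell_e)\le r\le\rho_{I_*}(\ell_e)$, and $g_e(J)\ge1/4$ for all $I\subset J\subset I_*$. Then $\sigma(B_I(x,r))\gtrsim\#\calE\cdot Dr^n$.
\end{lemma}

\begin{proof}
For $e\in\calE$, choose $I\subset J\subset I_*$ with $r/K_0\le\rho_J(\ell_e)\le r$. Then $B_J(x,\rho_J(\ell_e))\subset B_I(x,r)$, so \eqref{coneToBall} gives $\sigma(B_I(x,r)\cap A(x,\ell_e))\gtrsim Dr^n$. The sets $A(x,\ell_e)$ are disjoint.
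\end{proof}

\subsection{Stopping the martingales}
Let $\calS$ be the family of maximal cubes $I\subset I_*$ satisfying one of the following conditions:
\begin{itemize}
\item[(up)] some child $J$ of $I$ has $w(J)\ge(1+\epsilon^2)w_*$;
\item[(down)] $w(I)\le(1-\epsilon)w_*$.
\end{itemize}
Call $I\subset I_*$ \emph{admissible} if it is not strictly contained in a cube of $\calS$. For small $\epsilon$,
\begin{equation}\label{wRange}
w_*/2\le w(I)\le(1+\epsilon^2)w_*\qquad\text{for admissible }I.
\end{equation}
Indeed, if $I\ne I_*$, the parent of $I$ satisfies neither condition. So $w$ is below $(1+\epsilon^2)w_*$ on all its children, and the average of these values exceeds $(1-\epsilon)w_*$.

Since $w$ is a martingale, \eqref{wRange} implies that the cubes of $\calS$ satisfying (down) have total measure at most $\epsilon|I_*|$. By the Lebesgue density theorem, it also implies that almost every $t\in I_*\setminus\bigcup\calS$ belongs to $G$.

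Let $\Lambda:=CH^2$, with $C$ large. By \eqref{coneToBall} and \eqref{peakToMax}, the inequality $g_e(I)>\Lambda$ then implies that $M_t(x)>H$ for all $t\in I$.

Fix $x$ and $e$, choose $t\in I_*$ uniformly at random, and follow the cubes $I\ni t$ downwards from $I_*$. Stop as soon as $g_e(I)<1/4$, or $g_e(I)>\Lambda$, or $I\in\calS$. The stopped martingale is $\lesssim\Lambda$, so its final value has expectation $1$. Summing over $e$ and averaging over $x$, we obtain the total $\langle m\rangle$. We now go through the contributions to this total.

\emph{Stopping with $g_e<1/4$.} This contributes at most $\langle m\rangle/4$.

\emph{Stopping with $g_e>\Lambda$.} Here $t$ lies in an admissible cube on which $M_{\cdot}(x)>H$ everywhere. By \eqref{wRange}, the union of such cubes has measure at most $(2/w_*)|\{t\in G\cap I_*:M_t(x)>H\}|$. By \eqref{hyp}, the average of this over $x$ is at most $2|I_*|/N$. Since $m\le N$, the contribution is $\lesssim\Lambda$.

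\emph{Never stopping.} We may assume that $t\in G$. If $M_t(x)\le H$, the number of indices which never stop is $\lesssim H/D\le H^2$. This follows from \eqref{peakToMax} and Lemma \ref{gather}, applied with $r=\min_e\rho_{I_*}(\ell_e)$ and a small cube $I\ni t$. The other points $x$ have relative measure at most $1/N$. So the contribution is $\lesssim\Lambda H^2\lesssim H^4$.

\emph{Reaching a cube of $\calS$.} In the remaining case, we stop at some $I\in\calS$, and $1/4\le g_e(J)\le\Lambda$ for all $I\subset J\subset I_*$. We then say that $e$ \emph{reaches} $I$. Call a cube $J$ \emph{flat for $e$} if $b_J^D(x,\rho_J(\ell_e))\le\zeta D$, and let $i_e(I)$ be the number of flat cubes $J$ with $I\subsetneq J\subset I_*$. By Lemma \ref{flatLemma}, the stopped process $2^{i_e}g_e^{1/2}$ is a supermartingale, and it starts from $1$. If $2^{i_e}>8g_e$ and $g_e\ge1/4$, then $g_e\le\frac142^{i_e}g_e^{1/2}$. So the indices reaching a cube $I$ with $2^{i_e(I)}>8g_e(I)$ contribute at most $\langle m\rangle/4$.

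For $I\in\calS$, let $\calE_s(x,I)$ be the set of indices $e$ which reach $I$, for which $s$ is the least non-negative integer with $g_e(I)\le2^s$, and which satisfy $i_e(I)\le s+3$. We have shown that
\begin{equation}\label{budget}
\frac12\langle m\rangle\le CH^4+\sum_{I\in\calS}\frac{|I|}{|I_*|}\sum_{1\le2^s\le2\Lambda}2^s\langle\#\calE_s(\cdot,I)\rangle.
\end{equation}

\subsection{From surviving indices to new cycles}
Fix $x$, $I\in\calS$ and $s$, and abbreviate $\calE_s:=\calE_s(x,I)$. We divide $\calE_s$ into classes.

Put $e\in\calE_{s,j}$ if the smallest cube $J$ with $I\subset J\subset I_*$ which is not flat for $e$ lies $j$ generations above $I$. Then $0\le j\le s+4$. By Remark \ref{basic}(b), the radius $r_e:=\rho_J(\ell_e)=K_0^j\rho_I(\ell_e)$ satisfies
\begin{equation}\label{sep1}
b_I^D(x,r_e)\gtrsim C^{-s}D.
\end{equation}
Put $e\in\calE_{s,\infty}$ if there is no such cube $J$. Then $I$ lies at most $s+3$ generations below $I_*$, and the same remark gives
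\begin{equation}\label{sep2}
\sum_{r\in S_e}b_I^D(x,r)\gtrsim C^{-s}D.
\end{equation}

By \eqref{coneToBall}, the radius $\rho_I(\ell_e)$ is a $c2^sD$-peak of $(x,I)$ for every $e\in\calE_s$. Fix $s_0=s_0(d)\ge0$ such that $c2^s\ge2^{s/2}$ for $s>s_0$.

\emph{The case $s>s_0$.} To $e\in\calE_{s,j}$ we associate the interval $[\rho_I(\ell_e),r_e]$. To $e\in\calE_{s,\infty}$ we associate the smallest interval containing $S_e$ and $\rho_I(\ell_e)$. Within each class, these intervals have overlap $\lesssim s$. Each contains a $2^{s/2}D$-peak. So \eqref{sep1}, \eqref{sep2} and Remark \ref{basic} give
\[ \#\calE_s\lesssim C^s\big(\Cyc_I^{2^{s/2}D}(x)+1\big). \]
As $\#\calE_s\le N$, we may truncate the number of cycles at $N$. By \eqref{apriori} and \eqref{wRange},
\begin{equation}\label{high}
\langle\#\calE_s(\cdot,I)\rangle\lesssim C^s\big(2^a2^{-qs/2}\calN_*+1\big),\qquad s>s_0.
\end{equation}

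\emph{The case $s\le s_0$.} The peaks $\rho_I(\ell_e)$ may now be lower than $D$, so we use the old peaks $R_1>\dots>R_{m(x)}$ instead. They are still $D$-peaks of $(x,I)$. In particular, \eqref{sep2} gives $\#\calE_{s,\infty}\lesssim\Cyc_I^D(x)+1$.

Fix a finite $j$, and let $R_{m(x)+1}$ be a radius smaller than $R_{m(x)}$ and all the $r_e$. For $1\le h\le m(x)$, put
\[ \nu_h:=\#\{e\in\calE_{s,j}:e\ge2,\ R_{h+1}\le r_e<R_h\}. \]
For $e\ge2$ we have $r_e\le\rho_{I_*}(\ell_e)<R_{e-1}$. Hence $\#\calE_{s,j}\le1+\sum_h\nu_h$, and every index counted by $\nu_h$ satisfies $e\le h+1$. All but at most two of these indices satisfy $e<h$, and therefore
\[ \rho_I(\ell_e)\le r_e<R_h<\rho_{I_*}(\ell_e). \]
Let $u(h)\ge0$ be the largest integer such that $R_h$ is a $2^{u(h)}D$-peak of $(x,I)$. Lemma \ref{gather}, with $r=R_h$, shows that $\nu_h\lesssim2^{u(h)}$.

The intervals $[R_{h+1},R_h]$ have overlap at most $2$. If $\nu_h\ge1$, such an interval contains a radius satisfying \eqref{sep1}, as well as a $2^{u(h)}D$-peak. By Remark \ref{basic}, the number of $h$ with $\nu_h\ge1$ and $u(h)=u$ is thus $\lesssim2^u(\Cyc_I^{2^uD}(x)+1)$.

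Fix one $t\in I\cap G$. If $M_t(x)\le H$, then $2^{u(h)}\le H^2$ by \eqref{peakToMax}, and we conclude that
\[ \#\calE_s\lesssim\sum_{1\le2^u\le H^2}4^u\big(\Cyc_I^{2^uD}(x)+1\big). \]
The other points $x$ contribute at most $1$ to $\langle\#\calE_s\rangle$, by \eqref{hyp}.

Now assume that $I$ satisfies (up), and let $J$ be the child in that condition. By Remark \ref{basic}, $\Cyc_I^{D'}\lesssim\Cyc_J^{D'}+1$ for every $D'$. We truncate at $N$ as before, and apply \eqref{apriori} to $J$. Since $q\ge3$,
\begin{equation}\label{medium}
\langle\#\calE_s(\cdot,I)\rangle\lesssim(1+\epsilon^2)^{-a}\calN_*+H^4,\qquad s\le s_0.
\end{equation}
For the other cubes of $\calS$, which have total measure at most $\epsilon|I_*|$, we only use $\langle\#\calE_s\rangle\le\langle m\rangle\le\calN_*$.

Inserting this bound, \eqref{high} and \eqref{medium} in \eqref{budget}, and recalling \eqref{manyCones}, we arrive at
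\[ \calN_*\lesssim H^C+\Big(\epsilon+(1+\epsilon^2)^{-a}+2^a\sum_{s\ge1}C^s2^{-qs/2}\Big)\calN_*. \]
Choose $\epsilon$, then $a$, and then $q$, so that the last term can be absorbed. As $\calN_*\le N<\infty$, we obtain $\calN_*\lesssim H^C$. Proposition \ref{mainProp} is proved. \qed

\section{Proof of Theorem \ref{familyThm}}\label{secFamily}

Every cube $Q\subset\R^d$ satisfies $\mu_t(Q)\le|P_t(Q)|\lesssim\ell(Q)^n$, so $\Theta_\mu\lesssim1$. We may assume that $\theta$ is smaller than a dimensional constant. Put
\[ \beta(Q)^2:=\inf_L\ell(Q)^{-n-2}\int_Q\dist(y,L)^2\,d\mu(y)\lesssim1. \]
By the one-third trick, it suffices to prove that
\begin{equation}\label{goal}
\sum_{Q\in\calQ}\beta(Q)^2\mu(Q)\lesssim\theta^{-C}\|\mu\|
\end{equation}
for every finite family $\calQ$ of cubes from one dyadic grid, all satisfying $\mu(Q)\ge\theta\ell(Q)^n$. With $C_*$ from Proposition \ref{mainProp} and a large dimensional constant $C_2$, set
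\[ H:=\theta^{-2},\qquad N:=\lceil4H^{C_*}\rceil,\qquad\eta:=\theta/N,\qquad M:=C_2N. \]

\subsection{Blocks of scales}
For $R\in\calQ$, let $\Next(R)$ be the family of maximal cubes $Q\in\calQ$ with $Q\subsetneq R$ and
\begin{equation}\label{next}
\sum_{P\in\calQ,\ Q\subsetneq P\subset R}\beta(P)^2\ge M.
\end{equation}
Let $\calG$ be the family obtained from the maximal cubes of $\calQ$ by iterating $\Next$, the maximal cubes included. Assign each cube of $\calQ$ to the smallest cube of $\calG$ containing it. The cubes assigned to $R$ and containing a given point have $\sum\beta^2\le M+C$. So the left side of \eqref{goal} is $\lesssim M\sum_{R\in\calG}\mu(R)$.

For a set $F$ with $\mu(F)>0$, put $w_F(t):=\mu_t(F)/\mu(F)$. Then $\int_{I_0}w_F\,dt=1$, and $w_Q\le C_3/\theta$ for $Q\in\calQ$. For $R\in\calG$, let $R^0:=R\setminus\bigcup\Next(R)$ and
\[ v_R(t):=\sum_{Q\in\Next(R)}\mu(Q)\,|w_Q(t)-w_R(t)|^2. \]

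Let $\Phi$ be the convex $C^1$ function which equals $s^2$ on $[0,C_3/\theta]$ and is affine after that. Then $\Phi(s)\lesssim s/\theta$. Comparing $\Phi$ with its tangent at $w_R(t)$, we get for almost every $t$
\[ v_R\le\sum_{Q\in\Next(R)}\mu(Q)\Phi(w_Q)+\mu(R^0)\Phi(w_{R^0})-\mu(R)\Phi(w_R), \]
where the middle term is omitted if $\mu(R^0)=0$. The sum over $R\in\calG$ telescopes, and the sets $R^0$ are disjoint. Hence
\[ \sum_{R\in\calG}\Big(\mu(R^0)+\int_{I_0}v_R\,dt\Big)\lesssim\theta^{-1}\|\mu\|. \]
Therefore \eqref{goal} will follow once we prove that
\begin{equation}\label{blockClaim}
\mu(R^0)+\int_{I_0}v_R\,dt\ge\eta^2\mu(R),\qquad R\in\calG.
\end{equation}

\subsection{Proof of \eqref{blockClaim}}
Suppose that \eqref{blockClaim} fails for some $R$. Let $\lambda_Q$ be normalised Lebesgue measure on $Q$, and define
\[ \sigma:=\mu|_{R^0}+\sum_{Q\in\Next(R)}\mu(Q)\lambda_Q,\qquad\nu_t:=\sum_{Q\in\Next(R)}\mu_t(Q)\lambda_Q. \]
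Thus $\|\sigma\|=\mu(R)$. We will show that $\sigma$ contradicts Proposition \ref{mainProp}.

Let $G:=\{t:w_R(t)\ge1/2,\ v_R(t)\le\eta\mu(R)\}$. The first condition holds on a set of measure $\gtrsim\theta$, and the second fails on a set of measure at most $\eta$. So $|G|\ge1/H$.

Next we check \eqref{hyp}. Fix $t\in G$. The cubes $Q\in\Next(R)$ with $w_Q(t)<1/4$ have total $\mu$-measure at most $16\eta\mu(R)$. Hence $\sigma\le4\nu_t+\sigma_t$ for a measure $\sigma_t$ with $\|\sigma_t\|\lesssim\eta\|\sigma\|$.

Let $h$ be the density of $P_{t\sharp}\nu_t$, and let $\calM$ be the Hardy--Littlewood maximal operator on $\R^n$. For $\psi\ge0$ and $y\in Q$, we have $\int\psi\circ P_t\,d\lambda_Q\lesssim\calM\psi(P_t(y))$. Consequently
\[ \int\psi h\lesssim\int\calM\psi\,dP_{t\sharp}(\mu_t|_R). \]
The last measure has density at most $1$. With $u:=C_*+3$, duality and the maximal theorem give
\[ \int(\calM h)^u\lesssim\int h^u\lesssim\mu_t(R)\lesssim\theta^{-1}\|\sigma\|. \]
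If $M_t(x)>H$, then $P_t(x)$ lies in $U:=\{\calM h>cH\}$ or in $U':=\{\calM(P_{t\sharp}\sigma_t)>cH\}$. We have $|U'|\lesssim\|\sigma_t\|/H$, and $h\le cH$ almost everywhere outside $U$. Thus
\[ \sigma(\{M_t>H\})\le\|\sigma_t\|+4\int_Uh+4cH|U'|\lesssim\big(\eta+\theta^{-1}H^{1-u}\big)\|\sigma\|. \]
For small $\theta$, this proves \eqref{hyp}.

Finally we count cycles. Let $x\in Q\in\Next(R)$, and let $P$ be a cube in the sum \eqref{next}. Every cube of $\Next(R)$ is either contained in $P$ or disjoint from it, so $\sigma(P)=\mu(P)\ge\theta\ell(P)^n$. For every plane $L$ and every cube $\tilde Q$, equivalence of norms on affine maps gives
\[ \sup_{\tilde Q}\dist(\cdot,L)^2\lesssim\int\dist(\cdot,L)^2\,d\lambda_{\tilde Q}. \]
Hence $\int_P\dist(\cdot,L)^2\,d\mu\lesssim\int_P\dist(\cdot,L)^2\,d\sigma$. So, with $C_1$ as in Section \ref{secLemma}, the radius $C_1\ell(P)$ is a $(1/H)$-peak of $(x,I_0)$, and
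\[ b_{I_0}^{1/H}(x,C_1\ell(P))\gtrsim\beta(P)^2. \]
The numbers $\beta(P)^2$ are $\lesssim1$, and their sum is at least $C_2N$. Grouping consecutive cubes $P$, we obtain $\Cyc_{I_0}^{1/H}(x)\ge N$ if $C_2$ is large. This holds for all $x\in R\setminus R^0$, so
\[ \langle\min(\Cyc_{I_0}^{1/H},N)\rangle\ge N/2>H^{C_*}. \]
This contradicts Proposition \ref{mainProp}. The proofs of Theorems \ref{familyThm} and \ref{mainThm} are complete. \qed

\section{Proofs of the corollaries}

In both proofs we may assume that $\Fav(E)>0$. By Theorem \ref{mainThm}, there is a measure $\mu$ on $E$ satisfying $\mu(E)\gtrsim\Fav(E)$, $\Theta_\mu\le1$ and \eqref{energy}.

\begin{proof}[Proof of Corollary \ref{corPorous}]
Here the constants may depend on $\lambda$. Fix a ball $B(x,r)$, a plane $L$, and $0<\tau<1$. Let $Y$ be the set of points of $E\cap B(x,r)$ within distance $\tau r$ of $L$.

By porosity, there is an integer $m=m(d,\lambda)\ge3$ with the following property. Whenever a cube in $L$ of side-length at least $m\tau r$ is divided into $m^n$ equal parts, one of them misses the orthogonal projection of $Y$ to $L$. Iterating, we cover $Y$ by $\lesssim\tau^{\xi-n}$ balls of radius $\tau r$, where $\xi>0$ is defined by $m^{n-\xi}=m^n-1$. So $\mu(Y)\lesssim\tau^\xi r^n$.

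Choosing $\tau=c\,\Theta_\mu(x,r)^{1/\xi}$, we get $\mu(Y)\le\mu(B(x,r))/2$. Since $L$ was arbitrary,
\[ \beta_\mu(x,r)^2\gtrsim\Theta_\mu(x,r)^{1+2/\xi}. \]
With $p':=p+1+2/\xi$, it follows that $\iint\Theta_\mu^{p'}\,\frac{dr}r\,d\mu\lesssim\mu(E)$. Multiplying $\mu$ by a constant proves the first claim.

For the second, let $\sqrt d\,2^{-j}\le r\le2\sqrt d\,2^{-j}$. Summing over the dyadic cubes of side-length $2^{-j}$ and using H\"older's inequality,
\[ \int\Theta_\mu(x,r)^{p'}\,d\mu(x)\gtrsim2^{jnp'}\sum_Q\mu(Q)^{1+p'}\ge\mu(E)^{1+p'}(2^{-jn}N_j)^{-p'}. \]
Integrate in $r$ and sum over $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corLower}]
We have $\mu(E)\gtrsim\tau\calH^n(E)$. Let $F$ be the set of $x\in E$ such that $\mu(B(x,r))\ge c\tau\calH^n(E\cap B(x,r))$ for all $0<r\le\diam(E)$. If $c$ is small, the Besicovitch covering theorem gives $\mu(F)\ge\mu(E)/2$. For $x\in F$ and $r\le\diam(E)$, we have $\Theta_\mu(x,r)\gtrsim\tau/A$. For larger $r$, we have $\beta_\mu(x,r)^2\le(\diam(E)/r)^n$. So \eqref{energy} implies
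\[ \int_F\int_0^\infty\beta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\lesssim(A/\tau)^p\mu(F). \]
A small multiple of $(\tau/A)^p\mu|_F$ is therefore a competitor in the definition of $\Gamma_0(E)$.
\end{proof}

\appendix
\section{The directions determined by a flat measure}\label{app}

\begin{proof}[Proof of Lemma \ref{flatLemma}]
After an affine change of variables and a rescaling of $\sigma$, we may assume that $I=I_0$, $x=0$ and $\ell=1$. Write $f_J:=f_J(0,1)$ and $B:=B_{I_0}(0,C_0)$. Only the points of $B$ contribute to the numbers $f_J$.

By assumption, there is a plane $L$ with $\dist(0,L)\lesssim\zeta^{1/2}$ and $\int_B\dist(y,L)^2\,d\sigma\lesssim\zeta D$. Let $V$ be the subspace parallel to $L$, and put
\[ Y:=\{y\in B:\dist(y,V)>1/K_0\}. \]
If $\zeta$ is small in terms of $K_0$, then $\sigma(Y)\lesssim K_0^2\zeta D$. Split $f_J=f_J^{(1)}+f_J^{(2)}$, where $f_J^{(1)}$ is the contribution of $Y$. By \eqref{kernel}, the average of $f_J^{(1)}$ is $\lesssim\sigma(Y)$. This is at most $f_I/16$ if $\zeta$ is small in terms of $K_0$ and $\delta$.

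Suppose that $f_J^{(2)}>0$. Then there are $y\in B\setminus Y$ with $|y''|\ge1$, and $t_0\in J$ with $P_{t_0}(y)=0$. For large $K_0$, we thus find $v\in V$ with $|v|\sim1$ and $|P_t(v)|\lesssim1/K_0$ for all $t\in J$. So $J$ is contained in
\[ Z_V:=\{t\in I_0:|\det(P_t|_V)|\le C/K_0\}, \]
where the determinant is computed in an orthonormal basis of $V$.

The polynomial $t\mapsto\det(P_t|_V)$ does not vanish identically. Indeed, the kernels of the maps $P_t$ form an open subset of $G(d,k)$, so one of them is transversal to $V$. These polynomials form a compact family, and each has a null zero set. Hence $\sup_V|Z_V|\to0$ as $K_0\to\infty$. Fix $K_0$ so that this supremum is at most $1/16$.

By the Cauchy--Schwarz inequality, the averages of $(f_J^{(1)})^{1/2}$ and $(f_J^{(2)})^{1/2}$ are now both at most $\frac14f_I^{1/2}$. This proves the lemma.
\end{proof}

\end{document}
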